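\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Abelian threefolds which are not direct summands of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
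\subjclass[2020]{14K02, 14H40, 14C25, 14G17}
\keywords{Abelian variety, Jacobian, Prym--Tyurin variety, integral Hodge conjecture}

\begin{document}

\begin{abstract}
We show that there are complex abelian threefolds which are not direct summands of any product of Jacobians. This settles the three--dimensional case of a problem of Voisin, for which counterexamples were known from dimension four on. More generally, let $A$ be the quotient of a product of $g\ge p+1$ very general elliptic curves by a diagonal subgroup of prime order $p$. We prove that multiplication by $n$ on $A$ factors through a product of Jacobians only if $p$ divides $n$. The same holds for very general abelian varieties of many polarization types, among them $(1,\dots,1,p)$. The proof goes by reduction to supersingular abelian varieties in characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

Every abelian variety is a quotient of a Jacobian, hence a factor of a Jacobian up to isogeny. It is much harder to decide whether the isogeny can be dispensed with. To measure this, let $A$ be an abelian variety over an algebraically closed field, and denote by $s(A)$ the least positive integer $n$ for which multiplication by $n$ factors as
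$$
A\longrightarrow JC_1\times\dots\times JC_r\longrightarrow A,
$$
where $C_1,\dots,C_r$ are smooth projective curves. Thus $s(A)=1$ exactly when $A$ is a direct summand of a product of Jacobians, no condition being imposed on polarizations. If $A$ is a Prym--Tyurin variety of exponent $e$, then $s(A)$ divides $e$, so $s(A)$ may be regarded as an unpolarized form of the Prym--Tyurin exponent.

The problem of whether every complex abelian variety is such a direct summand was put forward by Voisin \cite{Voisin}. By her work and that of Beckmann and de Gaay Fortman \cite{BGF}, it is equivalent to the integral Hodge conjecture for one--cycles on all abelian varieties.

For principally polarized abelian varieties (ppavs) a good deal is known. In dimension at most $3$ they are products of Jacobians \cite{OU}. In dimensions $4$ and $5$ the general one is a Prym variety \cite{Beauville}, and in dimension $6$ it is a Prym--Tyurin variety of exponent $6$ \cite{ADFIO}. In the opposite direction, Engel, de Gaay Fortman and Schreieder \cite{EGFS} proved that $s(A)$ is even for a very general ppav of dimension $g\ge4$, which gave the first counterexamples. It follows from the subsequent work of Engel and Schreieder \cite{ES} that a prime $p$ divides $s(A)$ for a very general ppav of dimension $g\ge 2p$.

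These results come from toric degenerations attached to regular matroids. They leave Voisin's problem open in dimension three, where a counterexample cannot carry a principal polarization, and where the integral Hodge conjecture holds by a theorem of Grabowski \cite{Grabowski}. They also give no information on the primes $p>g/2$.

We obtain counterexamples in dimension three, and reach all primes $p<g$, by dividing a product of elliptic curves by a single point of order $p$.

\begin{theorem}\label{thm:main}
Let $p$ be a prime and let $g\ge p+1$. Let $E_1,\dots,E_g$ be complex elliptic curves whose $j$--invariants are algebraically independent over $\mathbb Q$, and let $P_i\in E_i$ be points of order $p$. Then the abelian variety
$$
A=(E_1\times\dots\times E_g)/\langle(P_1,\dots,P_g)\rangle
$$
satisfies $s(A)=p$. In particular, it is not a direct summand of a product of Jacobians.
\end{theorem}

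The case $p=2$, $g=3$ gives the threefolds of the title. The varieties in Theorem \ref{thm:main} carry polarizations of many different types, and deforming them leads to our second result.

\begin{theorem}\label{thm:types}
Let $A$ be a very general complex abelian variety with a polarization of type $(d_1,\dots,d_g)$. If a prime $p$ divides $d_{j+1}/d_j$ for some $j\in\{1,\dots,g-1\}$ with $\max(j,g-j)\ge p$, then $p$ divides $s(A)$.
\end{theorem}

For the type $(1,\dots,1,d)$ this says that $s(A)$ is divisible by every prime factor $p<g$ of $d$. For threefolds it yields an exact criterion: $s(A)$ is even if and only if $d_3/d_1$ is even (Corollary \ref{cor:threefolds}). Some hypothesis on the polarization is necessary, because for $p=2,3,5$ every ppav of dimension $p+1$ has $s(A)$ prime to $p$. We do not decide the case of abelian surfaces; see Remark \ref{rem:open}.

The proof is independent of \cite{EGFS,ES} and uses only abelian varieties with good reduction. In characteristic $p$ the variety $A$ specializes to $E^g/\alpha_p$, with $E$ supersingular, and the subgroup $\alpha_p$ can be moved in a projective space $\PP^p$. These are the families of Moret-Bailly \cite{MB}, studied in higher dimension by R\"ossler and Schr\"oer \cite{RS}. We find a class in $H^p(\PP^p,\cO(-p-1))$ which would be killed by an alteration of $\PP^p$ if $s(A)$ were prime to $p$. Hochster's Frobenius argument for the monomial conjecture \cite{Hochster} shows that no alteration kills it. The underlying phenomenon is that the coherent cohomology of an abelian scheme of relative dimension greater than $p$ need not split in characteristic $p$. It was brought to light, for a different purpose, by Petrov \cite{Petrov}.

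Section \ref{sec:prelim} collects the formal properties of $s(A)$ and the facts in characteristic $p$ that we need. In Section \ref{sec:obstruction} we derive a cohomological constraint from a factorization through Jacobians. Section \ref{sec:quotients} applies it to the supersingular family and proves Theorem \ref{thm:main}. Section \ref{sec:polarized} contains the proof of Theorem \ref{thm:types} and the consequences for threefolds, cyclic coverings and one--cycles.

\section{Preliminaries}\label{sec:prelim}

We write $\widehat A$ for the dual of an abelian variety or abelian scheme $A$, and $n_A$ for multiplication by $n$. An \emph{alteration} is a proper, surjective, generically finite morphism of integral schemes.

\subsection{Factorizations through Jacobians}
Let $A$ be an abelian variety over an algebraically closed field. Smooth projective curves are allowed to be disconnected, so that $JC=\Pic^0(C)$ stands for an arbitrary product of Jacobians. The integers $n$ such that $n_A$ factors through some $JC$ form an ideal of $\Z$, as one sees by taking disjoint unions of curves. This ideal is non--zero by Poincar\'e's reducibility theorem, and $s(A)$ is its positive generator. The following three properties are immediate, the first one because Jacobians are self--dual.
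\begin{enumerate}
\item[(S1)] $s(\widehat A)=s(A)$.
\item[(S2)] $s(A)$ divides $s(A\times A')$ for every abelian variety $A'$.
\item[(S3)] If $A$ and $A'$ are related by an isogeny of degree $m$, then $s(A)$ divides $m\,s(A')$.
\end{enumerate}

By the Albanese property, every homomorphism $JC\to A$ has the form $b_*$ for a morphism $b:C\to A$. Dually, every homomorphism $A=\Pic^0(\widehat A)\to JC$ has the form $a^*$ for a morphism $a:C\to\widehat A$. Hence $s(A)$ divides $n$ if and only if there are a curve $C$ and morphisms
\begin{equation}\label{eq:ab}
a:C\to\widehat A,\qquad b:C\to A\qquad\text{with}\qquad b_*\circ a^*=n_A.
\end{equation}

\begin{lemma}\label{lem:spec}
The integer $s(A)$ does not change under extension of the algebraically closed base field. If $\cA\to S$ is an abelian scheme over an integral noetherian scheme, with geometric generic fibre $A$, then $s(A_0)$ divides $s(A)$ for every geometric fibre $A_0$.
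\end{lemma}

\begin{proof}
A factorization over a larger field spreads out, together with its smooth curves, over a finitely generated algebra over the base field. Restricting it to a closed point proves the first assertion.

For the second we may assume that $S$ is the spectrum of a discrete valuation ring and that $A_0$ lies over the closed point. Indeed, a noetherian local domain which is not a field is dominated by a discrete valuation ring with the same fraction field. Write $n_A=v\circ u$ with $u:A\to JC$ and $v:JC\to A$. After a finite extension, these data are defined over the fraction field and $C$ has semistable reduction. The maps $u$ and $v$ extend to the identity component $\mathcal J^0$ of the N\'eron model of $JC$. The geometric special fibre of $\mathcal J^0$ is an extension of a product of Jacobians $J'$ by a torus \cite[Chapter 9]{BLR}. A homomorphism from a torus to $A_0$ is trivial, so $n_{A_0}$ factors through $J'$.
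\end{proof}

In particular, in an irreducible family of complex abelian varieties, the value of $s$ on any member divides its value on a very general member.

\subsection{Subgroups of order $p$ in characteristic $p$}\label{sec:alpha}
Let $Y$ be a scheme of characteristic $p$ and let $L$ be a line bundle on $Y$, regarded as a vector group. We denote by
$$
\alpha_L=\ker\bigl(F:L\to L^{\otimes p}\bigr)
$$
the kernel of the relative Frobenius. It is the twist of $\alpha_p$ by $L$. Since $\alpha_p$ is self--dual and the dual of a homothety is the same homothety, the Cartier dual of $\alpha_L$ is $\alpha_{L^{-1}}$.

\begin{lemma}\label{lem:alpha}
Let $\mathcal B\to\cA$ be an isogeny of abelian schemes over $Y$ with kernel $\alpha_L$, and let $\rho:\widehat\cA\to\widehat{\mathcal B}$ be the dual isogeny.
\begin{enumerate}
\item[(a)] There is a surjection $\Lie\cA\to L^{\otimes p}$.
\item[(b)] The sheaf $\rho_*\cO_{\widehat\cA}$ has a filtration whose graded pieces are the pullbacks to $\widehat{\mathcal B}$ of the line bundles $\cO_Y,L,\dots,L^{\otimes(p-1)}$.
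\end{enumerate}
\end{lemma}

\begin{proof}
If a finite flat group scheme is the kernel of a faithfully flat homomorphism $H\to H'$ of smooth group schemes, then $[\Lie H\to\Lie H']$ is its Lie complex, that is, the dual of the restriction of its cotangent complex to the zero section (see \cite[\S2]{Illusie}). So the cokernel of $\Lie H\to\Lie H'$ depends only on the kernel of $H\to H'$. For $F:L\to L^{\otimes p}$ the differential is zero and the cokernel is $L^{\otimes p}$. Hence $L^{\otimes p}$ is also the cokernel of $\Lie\mathcal B\to\Lie\cA$, which proves (a).

The morphism $\rho$ is a torsor under $\alpha_{L^{-1}}$. Therefore $\rho_*\cO_{\widehat\cA}$ is obtained by twisting, by this torsor, the coordinate algebra
$$
\cO(\alpha_{L^{-1}})=\cO_Y\oplus L\oplus\dots\oplus L^{\otimes(p-1)},
$$
on which $\alpha_{L^{-1}}$ acts by translation. In a local coordinate $x$, a translation sends $x^i$ to $(x+c)^i$. It thus preserves the filtration by degree and acts trivially on the graded pieces. This filtration descends to $\rho_*\cO_{\widehat\cA}$, and (b) follows.
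\end{proof}

\subsection{The top cohomology of projective space}
The next lemma is known; see \cite{Bhatt} for a general treatment of such statements. We include its proof, which follows Hochster \cite{Hochster}.

\begin{lemma}\label{lem:hochster}
Let $k$ be a field of characteristic $p$, let $Y=\PP^r_k$, and let $f:Y'\to Y$ be an alteration. Then
$$
f^*:H^r(Y,\cO_Y(-r-1))\longrightarrow H^r(Y',f^*\cO_Y(-r-1))
$$
is injective.
\end{lemma}

\begin{proof}
Complete the natural map to a distinguished triangle
$$
\mathcal K\xrightarrow{\ \kappa\ }\cO_Y\longrightarrow Rf_*\cO_{Y'}\longrightarrow\mathcal K[1]
$$
of perfect complexes. At the generic point of $Y$ the second arrow is an inclusion of fields, hence split injective. So $\kappa$ vanishes on the complement $U$ of some hypersurface $\{h=0\}$. We have
$$
\Hom_U(\mathcal K|_U,\cO_U)=\varinjlim_N\Hom_Y(\mathcal K,\cO_Y(N\deg h)).
$$
After replacing $h$ by a power, we may therefore assume that $h\kappa=0$. Twisting the triangle and taking cohomology, we conclude that, for every $l\in\Z$, the non--zero form $h$ annihilates all classes in $H^r(Y,\cO_Y(l))$ whose pullback to $Y'$ is zero.

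The space $H^r(Y,\cO_Y(-r-1))$ is spanned by the class of the \v Cech cocycle $(x_0\cdots x_r)^{-1}$. Suppose that its pullback vanishes, and let $q$ be a power of $p$. For a line bundle $M$, the $q$--th power $M\to M^{\otimes q}$ is a map of sheaves of abelian groups, compatible with pullback. Hence the pullback of the class of $(x_0\cdots x_r)^{-q}$ vanishes too, and so this class is annihilated by $h$. This means that $h\in(x_0^q,\dots,x_r^q)$, which is absurd for $q>\deg h$.
\end{proof}

\section{An obstruction coming from families of curves}\label{sec:obstruction}

In this section $Y$ is an integral projective variety of dimension $r$ over an algebraically closed field, and $M$ is a line bundle on $Y$.

Let $\pi:X\to Y$ be a proper morphism. In the Leray spectral sequence
$$
E_2^{i,j}=H^i(Y,R^j\pi_*\cO_X\otimes M)\ \Longrightarrow\ H^{i+j}(X,\pi^*M)
$$
all terms with $i>r$ vanish. Thus $E_\infty^{r,1}$ is at the same time a quotient of $E_2^{r,1}$ and a subspace of the abutment, and we obtain an edge map
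$$
\varepsilon_X:H^r(Y,R^1\pi_*\cO_X\otimes M)\longrightarrow H^{r+1}(X,\pi^*M).
$$
The differentials arriving at $E^{r,1}$ start from terms with $j\ge2$. It follows that $\varepsilon_X$ is \emph{injective when the fibres of $\pi$ are curves}.

Now let $\cA\to Y$ be a projective abelian scheme and take $X=\widehat\cA$. Then $R^1\pi_*\cO_{\widehat\cA}=\Lie\cA$, compatibly with base change. A factorization through Jacobians transfers part of the injectivity from curves to $\widehat\cA$.

\begin{proposition}\label{prop:obstruction}
Let $A$ be the geometric generic fibre of $\cA\to Y$ and set $n=s(A)$. There exists an alteration $f:Y'\to Y$ such that every class $\xi\in H^r(Y,\Lie\cA\otimes M)$ with $\varepsilon_{\widehat\cA}(\xi)=0$ satisfies
$$
n\cdot f^*\xi=0\quad\text{in}\quad H^r\bigl(Y',f^*(\Lie\cA\otimes M)\bigr).
$$
\end{proposition}

\begin{proof}
Let $K$ be an algebraic closure of the function field of $Y$, and choose $C$, $a$ and $b$ over $K$ as in \eqref{eq:ab}. Components of $C$ on which $(a,b)$ is constant may be discarded. Each remaining component defines a stable map to the geometric generic fibre of $\widehat\cA\times_Y\cA\to Y$.

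In any characteristic, stable maps of given genus and degree to the fibres of a projective $Y$--scheme form an algebraic stack which is proper over $Y$ \cite{AO}. So $(C,a,b)$ is a $K$--point of a fibre product of such stacks. By Chow's lemma \cite{Olsson}, this product admits a proper surjection from a scheme $T$. Lift the $K$--point to $T$ and let $Y'$ be the reduced closure of its image. We obtain an alteration $f:Y'\to Y$, a flat proper family of nodal curves $\gamma:\cC\to Y'$ with geometric generic fibre $C$, and morphisms over $Y$
$$
a:\cC\to\widehat\cA,\qquad b:\cC\to\cA
$$
extending the given ones.

Pullback by $a$ defines a map
$$
u:f^*\Lie\cA=f^*R^1\pi_*\cO_{\widehat\cA}\longrightarrow R^1\gamma_*\cO_\cC.
$$
Pullback of invariant differentials by $b$ defines a map
$$
(f^*\Lie\cA)^\vee\longrightarrow\gamma_*\Omega^1_{\cC/Y'}\longrightarrow\gamma_*\omega_{\cC/Y'},
$$
whose transpose under relative duality we denote by $v:R^1\gamma_*\cO_\cC\to f^*\Lie\cA$. Over $K$, the map $u$ is the differential of $a^*:A\to JC$, and $v$ is, up to sign, the differential of $b_*:JC\to A$ \cite[Propositions 2.1 and 2.2]{Milne}. Hence $v\circ u=\pm n$ at the generic point. Since $Y'$ is integral and $f^*\Lie\cA$ is locally free,
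\begin{equation}\label{eq:vu}
v\circ u=\pm n\quad\text{on all of }Y'.
\end{equation}

Both $Y$ and $Y'$ have dimension $r$, and the functoriality of the Leray spectral sequence gives a commutative diagram
$$
\begin{tikzcd}[column sep=large,row sep=large]
H^r(Y,\Lie\cA\otimes M)\ar[r,"\varepsilon_{\widehat\cA}"]\ar[d,"u\circ f^*"'] & H^{r+1}(\widehat\cA,\pi^*M)\ar[d,"a^*"]\\
H^r(Y',R^1\gamma_*\cO_\cC\otimes f^*M)\ar[r,"\varepsilon_\cC"] & H^{r+1}(\cC,\gamma^*f^*M).
\end{tikzcd}
$$
The lower arrow is injective. So $\varepsilon_{\widehat\cA}(\xi)=0$ implies $u(f^*\xi)=0$, and applying $v$ gives $n\cdot f^*\xi=0$ by \eqref{eq:vu}.
\end{proof}

\section{Quotients of products of elliptic curves}\label{sec:quotients}

We first prove the analogue of Theorem \ref{thm:main} in characteristic $p$, and then lift the resulting abelian variety to characteristic zero.

\subsection{The supersingular family}
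Let $E$ be a supersingular elliptic curve over $\overline{\mathbb F}_p$, let $g\ge p+1$, and set $B=E^g$ and $V=\Lie B$. The Frobenius kernel of $B$ is $\alpha_p^g$, which we identify with the Frobenius kernel of the vector group $V$. Every line $y$ in $V$, defined over an extension field, thus determines a subgroup $G_y\simeq\alpha_p$ of $B$ with Lie algebra $y$. Over an algebraically closed field every subgroup scheme of order $p$ of $B$ is of this form. Indeed, $B$ has no point of order $p$, so such a subgroup is killed by Frobenius and is determined by its Lie algebra.

Fix a linear subspace $Y\simeq\PP^p$ of the projective space of lines in $V$; this is where the inequality $g\ge p+1$ is used. The tautological inclusion $\cO_Y(-1)\subset V\otimes\cO_Y$ embeds $\alpha_{\cO(-1)}$ in $B\times Y$. The quotient
$$
\cA=(B\times Y)/\alpha_{\cO(-1)}
$$
is an abelian scheme over $Y$ with fibres $B/G_y$. It is projective, being finite over $B^{(p)}\times Y$.

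\begin{theorem}\label{thm:charp}
If $y$ is a geometric generic point of $Y$, then $s(B/G_y)=p$.
\end{theorem}

\begin{proof}
Set $n=s(B/G_y)$. Since $s(B)=1$, property (S3) shows that $n$ divides $p$.

Let $\pi:\widehat\cA\to Y$ be the dual abelian scheme, let $\rho:\widehat\cA\to\widehat B\times Y$ be the dual of the quotient map, and take $M=\cO_Y(-1)$. By Lemma \ref{lem:alpha}(b), the sheaf $\rho_*\pi^*M$ has a filtration whose graded pieces are the pullbacks to $\widehat B\times Y$ of
$$
\cO_Y(-1),\ \cO_Y(-2),\ \dots,\ \cO_Y(-p).
$$
None of these line bundles has any cohomology on $Y\simeq\PP^p$. As $\rho$ is finite, the K\"unneth formula gives
$$
H^i(\widehat\cA,\pi^*M)=0\quad\text{for all }i.
$$
In particular the edge map $\varepsilon_{\widehat\cA}$ is zero.

On the other hand, Lemma \ref{lem:alpha}(a) provides a surjection $\Lie\cA\otimes M\to\cO_Y(-p-1)$. Since $\dim Y=p$, it induces a surjection
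$$
H^p(Y,\Lie\cA\otimes M)\longrightarrow H^p(Y,\cO_Y(-p-1)).
$$
Let $\zeta$ be a generator of the one--dimensional target and let $\xi$ be a preimage of $\zeta$. By Proposition \ref{prop:obstruction} there is an alteration $f:Y'\to Y$ with $n\cdot f^*\xi=0$, and therefore $n\cdot f^*\zeta=0$. But $f^*\zeta\neq0$ by Lemma \ref{lem:hochster}. Hence $p$ divides $n$.
\end{proof}

\subsection{Lifting to characteristic zero}
Let $k$ be an algebraically closed extension of $\overline{\mathbb F}_p$ and let $W=W(k)$ be its ring of Witt vectors. Consider the complete discrete valuation ring $R=W[\varpi]$, where $\varpi^p=p$. Its residue field is $k$. From now on $E$ and $B$ are regarded over $k$.

\begin{lemma}\label{lem:lift}
Let $y=(y_1:\dots:y_g)$ with $y_i\in k^*$ for all $i$. There exist elliptic curves $\cE_i$ over $R$ lifting $E$, and points $P_i\in\cE_i(R)$ of order $p$, with the following property. If $\cG\subset\cE_1\times\dots\times\cE_g$ is the schematic closure of the subgroup of the generic fibre generated by $P=(P_1,\dots,P_g)$, then the special fibre of $\cG$ is $G_y$.
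\end{lemma}

\begin{proof}
Consider the universal deformation of $E$ over $W[[t]]$, and let $x$ be a parameter of its formal group. Modulo $p$, multiplication by $p$ factors through Frobenius, so $[p](x)$ is a power series in $x^p$. The coefficient of $x^p$ is the Hasse invariant, which has a simple zero at $t=0$ by Igusa's theorem \cite[Theorem 12.4.3]{KM}. We may thus choose $t$ to be a lift of this coefficient, and then
$$
[p](x)=p\,x\,\varphi(t,x)+t\,x^p+x^{2p}\,\psi(t,x)\qquad\text{with }\varphi,\psi\in W[[t,x]].
$$

Lift $y_i$ to a unit $z_i\in R$. After division by $(\varpi z_i)^p$, the equation $[p](\varpi z_i)=0$ becomes
$$
t=-\varpi z_i^{1-p}\,\varphi(t,\varpi z_i)-\varpi^pz_i^p\,\psi(t,\varpi z_i).
$$
The right--hand side belongs to $\varpi R[[t]]$, so it defines a contraction of $\varpi R$, which has a fixed point $t_i$. Let $\cE_i$ be the lift of $E$ given by $t=t_i$, and let $P_i$ be the point of its formal group with $x(P_i)=\varpi z_i$. This point is non--zero and is killed by $p$.

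The closure $\cG$ is a finite flat subgroup scheme of order $p$, and $P\in\cG(R)$. Modulo $\varpi^2$, the point $P$ gives an element of
$$
\ker\bigl(\cG(R/\varpi^2)\to\cG(k)\bigr)=\Lie(\cG_k)\otimes_k\varpi R/\varpi^2R.
$$
In the coordinates on $\Lie B$ defined by $x$, this element is $(y_1,\dots,y_g)\otimes\varpi$. Hence $\cG_k$ is a subgroup of order $p$ of $B$ whose Lie algebra contains the line $y$, that is, $\cG_k=G_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (S3), $s(A)$ divides $p$. To prove that $p$ divides $s(A)$, choose the linear space $Y$ so that it is not contained in a coordinate hyperplane. Let $k$ be an algebraic closure of its function field and let $y\in Y(k)$ be the generic point. Lemma \ref{lem:lift} gives an abelian scheme $(\cE_1\times\dots\times\cE_g)/\cG$ over $R$ with special fibre $B/G_y$. Its geometric generic fibre $A'$ has characteristic zero, and $p$ divides $s(A')$ by Theorem \ref{thm:charp} and Lemma \ref{lem:spec}.

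Let $S=Y_1(5p)^g$, where $Y_1(5p)$ is the fine moduli scheme over $\mathbb Q$ of elliptic curves with a point of order $5p$. The scheme $S$ is integral of dimension $g$. Let $Q_1,\dots,Q_g$ be the universal points of order $5p$, and divide the product of the $g$ universal elliptic curves by the subgroup generated by $(5Q_1,\dots,5Q_g)$. Both $A$ and $A'$ are geometric fibres of the resulting abelian scheme. Moreover, $A$ lies over the generic point of $S$, because the $j(E_i)$ are algebraically independent. By Lemma \ref{lem:spec}, $s(A')$ divides $s(A)$.
\end{proof}

\section{Consequences for polarized abelian varieties}\label{sec:polarized}

All varieties in this section are defined over $\mathbb C$.

\subsection{Very general abelian varieties of a given type}
The link with Theorem \ref{thm:main} is that suitable product polarizations descend to the quotients considered there.

\begin{proof}[Proof of Theorem \ref{thm:types}]
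The moduli space of polarized abelian varieties of type $(d_1,\dots,d_g)$ is irreducible. By Lemma \ref{lem:spec}, it is enough to find one member $A_0$ such that $p$ divides $s(A_0)$. Passing to the dual polarization \cite[\S14.4]{BL} reverses the sequence of ratios $d_{i+1}/d_i$, and so replaces $j$ by $g-j$. In view of (S1), we may assume that $g-j\ge p$.

Let $E_1,\dots,E_g$ be elliptic curves with algebraically independent $j$--invariants, and let $e_i,f_i$ be a symplectic basis of $H_1(E_i,\Z)$. Endow their product with the product polarization whose alternating form satisfies
$$
\langle e_j,f_j\rangle=p\,d_j,\qquad\langle e_i,f_i\rangle=d_i\quad\text{for }i\ne j.
$$
Let $A_0$ be the quotient of the product by the point of order $p$ represented by
$$
e_j'=\frac1p\,(e_j+\dots+e_g).
$$
By hypothesis $p\,d_j$ divides $d_i$ for all $i>j$. Set $e_i'=e_i$ for $i\neq j$, set $f_i'=f_i$ for $i\le j$, and set
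$$
f_i'=f_i-\frac{d_i}{p\,d_j}\,f_j\quad\text{for }i>j.
$$
The vectors $e_i',f_i'$ form a basis of $H_1(A_0,\Z)$. They satisfy
$$
\langle e_i',e_l'\rangle=\langle f_i',f_l'\rangle=0,\qquad\langle e_i',f_l'\rangle=d_i\,\delta_{il}.
$$
Thus the polarization descends to a polarization of type $(d_1,\dots,d_g)$ on $A_0$.

Finally, $A_0=E_1\times\dots\times E_{j-1}\times A_1$, where $A_1$ is a quotient as in Theorem \ref{thm:main}, of dimension $g-j+1\ge p+1$. Hence $s(A_1)=p$, and $p$ divides $s(A_0)$ by (S2).
\end{proof}

In low dimension, the Prym and Prym--Tyurin constructions give bounds in the other direction.

\begin{lemma}\label{lem:upper}
If $A$ is an abelian surface, then $s(A)$ divides $2$. If $A$ is an abelian threefold, then $s(A)$ divides $6$.
\end{lemma}

\begin{proof}
A general ppav of dimension $4$ is a Prym variety \cite{Beauville}, and a general ppav of dimension $6$ is a Prym--Tyurin variety of exponent $6$ \cite{ADFIO}. By Lemma \ref{lem:spec}, every ppav $X$ of dimension $4$ satisfies $s(X)\mid2$, and every ppav $X$ of dimension $6$ satisfies $s(X)\mid 6$.

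Fix a prime $\ell$. Let $\mathcal P$ be the Poincar\'e bundle on $A\times\widehat A$, and let $H$ be an ample line bundle. For large $N$ the bundle $L=\mathcal P\otimes H^{\otimes\ell N}$ is ample. Its alternating form is congruent modulo $\ell$ to the unimodular form of $\mathcal P$, so the kernel $K(L)$ of the polarization has order prime to $\ell$. The quotient $X$ of $A\times\widehat A$ by a maximal isotropic subgroup of $K(L)$ is principally polarized. By (S2) and (S3), the $\ell$--part of $s(A)$ divides $s(X)$. As $\ell$ is arbitrary, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:threefolds}
Let $A$ be a very general polarized abelian threefold of type $(d_1,d_2,d_3)$, and set $d=d_3/d_1$. Then $s(A)$ divides $\gcd(6,d)$, and $s(A)$ is even if and only if $d$ is even. In particular, if $d$ is prime to $3$, then $A$ is a direct summand of a product of Jacobians if and only if $d$ is odd.
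\end{corollary}

\begin{proof}
Dividing the polarization by $d_1$, we may assume that $d_1=1$. If a prime $\ell$ does not divide $d$, then $A$ admits an isogeny of degree prime to $\ell$ onto a ppav. The latter is a product of Jacobians \cite{OU}, so $\ell$ does not divide $s(A)$ by (S3). Together with Lemma \ref{lem:upper}, this shows that $s(A)$ divides $\gcd(6,d)$.

If $d$ is even, then $d_2/d_1$ or $d_3/d_2$ is even, and in both cases Theorem \ref{thm:types} applies with $p=2$.
\end{proof}

\subsection{Cyclic coverings and one--cycles}
Theorem \ref{thm:main} also applies to a familiar abelian subvariety in the theory of coverings.

\begin{corollary}\label{cor:covers}
Let $C$ be a very general connected curve of genus $g\ge p+1$, and let $h:\widetilde C\to C$ be a connected cyclic \'etale covering of prime degree $p$. Then the abelian subvariety $h^*JC\subset J\widetilde C$ satisfies $s(h^*JC)=p$.
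\end{corollary}

\begin{proof}
We have $h^*JC\simeq JC/\langle\eta\rangle$, where $\eta$ is a point of order $p$ defining $h$. So $s(h^*JC)$ divides $p$ by (S3).

Let $C_0$ be a chain of elliptic curves $E_1,\dots,E_g$ as in Theorem \ref{thm:main}, and let $\eta_0=(P_1,\dots,P_g)\in JC_0$. Over an \'etale neighbourhood of $C_0$ in the stack of curves of compact type, the Jacobians form an abelian scheme and $\eta_0$ extends to a section of order $p$. The moduli space of pairs $(C,\eta)$ is irreducible, because $\mathrm{Sp}_{2g}(\Z)$ acts transitively on the non--zero vectors of $(\Z/p)^{2g}$. Hence $JC/\langle\eta\rangle$ specializes to $JC_0/\langle\eta_0\rangle$, and we conclude by Theorem \ref{thm:main} and Lemma \ref{lem:spec}.
\end{proof}

We end with the translation into algebraic cycles, which follows \cite{BGF,Voisin}. For an abelian variety $A$ of dimension $g$, the K\"unneth formula reads
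$$
H_2(\widehat A\times A,\Z)=H_2(\widehat A,\Z)\oplus\End H_1(A,\Z)\oplus H_2(A,\Z).
$$
The identity in the middle summand is an integral Hodge class $\iota_A$. Up to sign, it is Poincar\'e dual to $c_1(\mathcal P)^{2g-1}/(2g-1)!$.

\begin{corollary}\label{cor:ihc}
Let $A$ and $p$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:types}. If $n\,\iota_A$ is the class of a one--cycle on $\widehat A\times A$, then $p$ divides $n$.
\end{corollary}

\begin{proof}
Write $n\,\iota_A=\sum_i m_i\,(a_i,b_i)_*[C_i]$ with smooth curves $C_i$. The middle K\"unneth component of $(a_i,b_i)_*[C_i]$ is, up to a universal sign, the action of $b_{i*}\circ a_i^*$ on $H_1(A,\Z)$. Thus $n_A=\pm\sum_im_i\,b_{i*}\circ a_i^*$ factors through $\prod_iJC_i$, and so $s(A)$ divides $n$.
\end{proof}

\begin{remark}\label{rem:open}
Our argument needs $g\ge p+1$. By Lemma \ref{lem:upper}, two questions remain in dimension at most three, both with $g=p$. We do not know whether some abelian surface has $s(A)=2$, nor whether $3$ divides $s(A)$ for some abelian threefold.
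\end{remark}

\end{document}
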